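\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\ha}{\widehat}
\newcommand{\LR}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}

\title[Large solutions of the Zakharov--Kuznetsov equation]{Rigidity without compactness and a soliton resolution alternative for the Zakharov--Kuznetsov equation in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

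\begin{abstract}
We study finite energy solutions of the 3D Zakharov--Kuznetsov equation, of any size and without symmetry. We prove that a solution whose mass stays within distance $o(|t|)$ of a line with velocity outside the radiation cone is a single soliton. No compactness or decay is assumed. We deduce an alternative for every solution. Either it converges to a sum of solitons in the half-spaces $x_1>\beta t$, $\beta>0$, as $t\to\infty$, or one of its weak limits is a non-dispersing solution with zero velocity and negative energy. We exclude the second case under a transverse confinement condition, but not in general. The main tool is holomorphic continuation along the complex level sets of the dispersion relation.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the long time behavior of real valued solutions of the Zakharov--Kuznetsov equation
\begin{equation}\label{ZK}
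\begin{cases}
\partial_tu+\partial_1(\Delta u+u^2)=0,\qquad (t,x)\in\R\times\R^3,\\
u(0,\cdot)=u_0\in H^1(\R^3).
\end{cases}
\end{equation}
Here $x=(x_1,x')\in\R\times\R^2$ and $\partial_1=\partial_{x_1}$. The equation was derived in \cite{ZK} for ion-sound waves in a magnetized plasma; see \cite{LLS} for its justification. It conserves mass and energy,
\[
M(u)=\int u^2,\qquad E(u)=\int\frac12|\nabla u|^2-\frac13u^3.
\]
Kinoshita \cite{Kin} proved global well-posedness in $L^2$ in two dimensions. Herr and Kinoshita \cite{HK} did the same in three dimensions, and their theory gives a global solution of \eqref{ZK} which is bounded in $H^1$. The next question is what these global solutions do.

Two kinds of behavior are known. Linear waves have group velocities in the \emph{radiation cone}
\[
\Gamma=\{V\in\R^3: V_1\le-\sqrt3\,|V'|\}.
\]
Solitons $Q_c(x-cte_1)$, $c>0$, move the other way. Here $Q_c=cQ(\sqrt c\,\cdot)$, and $Q$ is the positive radial $H^1$ solution of $\Delta Q-Q+Q^2=0$. The Pohozaev identities give
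\begin{equation}\label{EQ}
M(Q_c)=\sqrt c\,M(Q),\qquad 6E(Q_c)+cM(Q_c)=0.
\end{equation}
The soliton resolution conjecture predicts that a solution splits into solitons and radiation. For \eqref{ZK} it is stated and tested numerically by Klein, Roudenko and Stoilov \cite{KRS}.

The rigorous results on solitons are perturbative. Orbital stability is due to de Bouard \cite{dB}. Asymptotic stability was proved by C\^ote, Mu\~noz, Pilod and Simpson \cite{CMPS} in 2D, by Farah, Holmer, Roudenko and Yang \cite{FHRY} in 3D, and by Pilod and Valet \cite{PV} for sums of solitons. Following Martel and Merle \cite{MM}, these works rest on Liouville theorems for solutions that are compact modulo translations and close to a soliton, and they use numerically verified sign conditions. For large data, M\'endez, Mu\~noz, Poblete and Pozo \cite{MMPP} proved decay in certain regions that contain no solitons. For the mass-critical generalized KdV equation, the dynamics up to and near the ground state mass was classified recently \cite{ZLL,Wang}.

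Our aim is to treat arbitrary data. We use the following notions.

\begin{defn}
A nonzero solution $U$ is \emph{coherent with velocity $V\in\R^3$} if, for every $\e>0$,
\[
\lim_{t\to\pm\infty}\int_{|x-Vt|>\e|t|}U(t,x)^2\,dx=0.
\]
A solution $U$ is a \emph{limit} of $u$ if there are $t_n\to+\infty$ and $x_n\in\R^3$ such that $u(t_n,x_n+\cdot)\rightharpoonup U(0)$ in $H^1$.
\end{defn}

Coherence is much weaker than compactness. A coherent solution may split into pieces that move arbitrarily far apart and meet again.

\begin{thm}\label{rigid}
Let $u$ be a coherent solution of \eqref{ZK} with velocity $V\notin\Gamma$. Then $V=ce_1$ with $c>0$, and $u(t,x)=Q_c(x-x_0-cte_1)$ for some $x_0\in\R^3$.
\end{thm}

The weak hypothesis allows us to apply this theorem to limits of a general solution.

\begin{thm}\label{main}
For every $u_0\in H^1(\R^3)$, at least one of the following holds.

\textnormal{(A)} There is a finite or infinite sequence $c_1\ge c_2\ge\dots>0$, possibly empty, with $\sum_jM(Q_{c_j})\le M(u_0)$, and there are points $p_j(t)$ with $p_j(t)/t\to c_je_1$ and $|p_j(t)-p_k(t)|\to\infty$ for $j\ne k$, such that
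\[
\lim_{t\to+\infty}\Bigl\|u(t)-\sum_{c_j>\beta}Q_{c_j}(\cdot-p_j(t))\Bigr\|_{H^1(x_1>\beta t)}=0
\]
for every $\beta>0$ different from all $c_j$.

\textnormal{(B)} Some limit $U$ of $u$ is coherent with velocity $0$ and has $E(U)<0$.
\end{thm}

The convergence in (A) holds along all times, and equal speeds are allowed. We expect that (B) never occurs, because a formal virial computation gives $V_1M+6E=0$ for coherent solutions. We have not been able to justify this computation when $V=0$. Thus Theorem \ref{main} falls short of an unconditional proof of the conjecture in the soliton region; it reduces that problem to one scenario. By Lemma \ref{virial}, a solution as in (B) must wander transversally to distances at least of order $t^{1/3}$. In particular we have the following.

\begin{cor}\label{cor}
If $\limsup_{t\to\infty}\|u(t)\|_{L^3(|x'|>R)}\to0$ as $R\to\infty$, then \textnormal{(A)} holds.
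\end{cor}

We describe the proof of Theorem \ref{rigid}. Weighted mass estimates, as in \cite{Kato,MM,CMPS}, give exponential decay in space with constants of size $e^{o(|t|)}$. A Hartogs type argument then continues $\ha u(t,\cdot)$ along the complex level sets of the dispersion relation. This is modeled on the Rellich type theorems of Littman \cite{Lit} and H\"ormander \cite{Hor}, but no Fourier transform in time is available here. The geometric input is that all these level sets, except one complex sphere, are connected to the real frequencies inside a suitable family of tubes. To see this we use the symmetrized variables of \cite{GH,Kin}. The positivity of $u^2$ forces the singularity on the sphere to be a simple pole, which improves $e^{o(|t|)}$ to a power of $t$. A division estimate then shows that $u$ is stationary in the moving frame.

For Theorem \ref{main}, the ergodic theorem shows that the mass and energy fluxes are carried on average by coherent solutions and by dispersed waves. Unless (B) holds, the quantity $6E+\beta M$ to the right of a plane moving with speed $\beta$ is therefore almost nonincreasing. Comparisons of the two fluxes go back to Martel, Merle and Tsai \cite{MMT} and Tao \cite{Tao}. Our errors are not summable in time. We overcome this by using that the lowest limiting value of this quantity is concave in $\beta$.

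Section 2 collects notation and the local conservation laws. Theorem \ref{rigid} is proved in Section 3. Section 4 establishes the averaged flux inequality, and Section 5 proves Theorem \ref{main}. The geometric Lemma \ref{connect} is proved in the Appendix.

\section{Preliminaries}
Constants may depend on $\sup_t\|u(t)\|_{H^1}$. We write $\ha f(k)=\int e^{-ik\cdot x}f\,dx$, where $k=(\xi,\eta)\in\C\times\C^2$ and the dot product is bilinear.

We use the following form of the theory in \cite{HK}. Solutions are obtained by contraction in the Hilbert space $X^{1,b}$, $b>1/2$, on time intervals whose length depends only on the $H^1$ norm. They are unique in this class, depend continuously on the data, and retain higher Sobolev regularity. A weak limit of a bounded sequence of such solutions lies in the same class and solves the equation by local compactness. Hence the flow is weakly continuous on bounded subsets of $H^1$, locally uniformly in time.

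Define the densities
\begin{gather*}
e=\tfrac12|\nabla u|^2-\tfrac13u^3,\qquad
j=\bigl(\tfrac43u^3-|\nabla u|^2\bigr)e_1-2\,\partial_1u\,\nabla u,\\
q=-\tfrac12(\Delta u+u^2)^2-|\nabla\partial_1u|^2+2u(\partial_1u)^2.
\end{gather*}
For smooth solutions, integration by parts gives
\begin{align}
\frac d{dt}\int u^2\chi&=\int u^2\partial_t\chi+j\cdot\nabla\chi+u^2\,\partial_1\Delta\chi,&&\chi=\chi(t,x),\label{mass}\\
\frac d{dt}\int e\chi&=\int e\,\partial_t\chi+q\,\partial_1\chi+\tfrac12(\partial_1u)^2\partial_1^3\chi,&&\chi=\chi(t,x_1).\label{energy}
\end{align}
Identity \eqref{mass} extends to $H^1$ solutions by approximation. Identity \eqref{energy} extends to those in $L^2_{\rm loc}(\R;H^2)$ by mollification in $x$, since the commutator in the nonlinearity tends to zero in $L^2_{\rm loc}(\R;H^1)$.

Fix an even $\vartheta\in C_c^\infty(\R)$ that is positive on $(-1,1)$, zero elsewhere, nonincreasing on $[0,1]$, and satisfies $\int\vartheta^2=1$. Put $\varphi(r)=\int_{-\infty}^r\vartheta^2$. A \emph{cut} is a triple $(t,y,L)$ with $y\in\R$ and $L\ge1$. Its \emph{layer} is the slab $|x_1-y|\le L$. We set
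\[
\mathcal M(t,y,L)=\int u^2(t)\,\varphi\Bigl(\frac{x_1-y}L\Bigr),\quad
\mathcal E(t,y,L)=\int e(t)\,\varphi\Bigl(\frac{x_1-y}L\Bigr),\quad
\F_\beta=6\mathcal E+\beta\mathcal M.
\]
Let $\rho=\varphi'((x_1-y)/L)$ and let $D$ be a unit cube. The Gagliardo--Nirenberg inequality for $f\sqrt\rho$ gives, for $0<\e\le1$,
\begin{equation}\label{cube}
\int_D|u|f^2\rho\le\|u\|_{L^2(D)}\int_D\e|\nabla f|^2\rho+C_\e f^2\rho+CL^{-2}f^2.
\end{equation}
By \eqref{cube} with $f=\partial_1u$, approximation and weak lower semicontinuity, \eqref{energy} holds with ``$\le$'' for all $H^1$ solutions when $\chi$ is the weight of a moving cut. Differential inequalities are understood in integrated form.

\begin{lem}\label{kato}
Let $\beta>0$, and let $y(t)$, $L(t)$ satisfy $|y'-\beta|+|L'|\le\beta/2$. Along the cuts $(t,y(t),L(t))$ we have $\frac d{dt}\F_\beta\le C/L$. Moreover, there is $\delta(\beta)>0$ such that
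\[
\frac d{dt}\mathcal M,\ \frac d{dt}\F_\beta\le-\frac1{CL}\int(u^2+|\nabla u|^2)\rho+\frac C{L^3}
\]
as long as $\|u(t)\|_{L^2(D)}\le\delta(\beta)$ for every unit cube $D$ meeting the layer.
\end{lem}
\begin{proof}
The weight satisfies $\partial_t\chi=-s\,\partial_1\chi$ with $\beta/2\le s\le3\beta/2$. The quadratic parts of $j_1-su^2$ and of $6q+\beta j_1-s(6e+\beta u^2)$ are negative. The remaining terms are bounded above by $C|u|^3$ and $C|u|(u^2+(\partial_1u)^2)$, respectively. Apply \eqref{cube} and sum over cubes.
\end{proof}

\section{Proof of the rigidity theorem}
Throughout this section $u$ is as in Theorem \ref{rigid}, and $v(t,x)=u(t,x+Vt)$.

\subsection{Exponential decay}
Let $\mathcal C=\{\kappa\in\R^3:|\kappa'|<\sqrt3\,\kappa_1\}$. The condition $V\notin\Gamma$ means that $V\cdot\kappa>0$ for some $\kappa\in\mathcal C$.

\begin{lem}\label{decay}
If $\kappa\in\mathcal C$ and $\kappa_1|\kappa|^2<V\cdot\kappa$, then $\|e^{\pm\kappa\cdot x}v(t)\|_{L^2}\le C_\e e^{\e|t|}$ for every $\e>0$.
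\end{lem}
\begin{proof}
Choose $b$ with $\kappa_1|\kappa|^2<b<V\cdot\kappa$, and put $\gamma=V\cdot\kappa-b$. For $t_0,a\in\R$ let
\[
r=\kappa\cdot(x-Vt)+\gamma(t-t_0)-a,\qquad I(t)=\int u^2(1+\tanh r),\qquad f=u\sech r.
\]
Since $2(\sech')^2-\sech\sech''=\sech^2$, identity \eqref{mass} becomes
\[
I'=-\int\mathfrak q(\nabla f)-(b-\kappa_1|\kappa|^2)\int f^2+\frac43\kappa_1\int uf^2,
\qquad\mathfrak q(p)=\kappa_1|p|^2+2p_1\,\kappa\cdot p.
\]
The form $\mathfrak q$ is positive definite because $\kappa\in\mathcal C$. Outside a ball $|x-Vt|\le C_\e+\e|t|$, the $L^2$ norm of $u$ is as small as we like. That part of the cubic term is absorbed, since $H^1\subset L^4$. Inside the ball we use $\sech^2r\le4e^{2r}$. Thus
\[
I'\le C_\e\exp\bigl(2\e|\kappa||t|+2\gamma(t-t_0)-2a\bigr).
\]
By coherence, $I(t)\to0$ as $t\to-\infty$. For small $\e$ we get $e^{2a}I(t_0)\le C_\e e^{2\e|\kappa||t_0|}$. Letting $a\to\infty$ proves the claim for $+\kappa$. The symmetry $(t,x)\mapsto(-t,-x)$ gives it for $-\kappa$.
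\end{proof}

The set of $\kappa$ for which this bound holds is convex, so it contains a ball around $0$. For $g\in C_c^\infty(\R^2)$, the equation now gives
\[
\frac d{dt}\int u\,g(x')=0,\qquad\frac d{dt}\int x_1u\,g(x')=\int u\,\Delta g+\int u^2g.
\]
Suppose $V'\ne0$. Then both differentiated integrals tend to zero as $t\to\pm\infty$. Hence $\int ug=0$ for all $g$, and then $\iint u^2g=0$ for all $g$. This is impossible. Therefore $V=ce_1$ with $c>0$.

By scaling we assume $c=1$, so that
\[
\partial_tv+\partial_1(\Delta v-v+v^2)=0.
\]
Call a function $a(t)\ge0$ \emph{tempered} if $\int e^{-\e|t|}a(t)\,dt<\infty$ for all $\e>0$. Put
\[
|\kappa|_*=(3\kappa_1^2+|\kappa'|^2)^{1/2}.
\]
By convexity, Lemma \ref{decay} covers all $\kappa$ with $|\kappa|<1$ and $|\kappa'|<\sqrt3/2$. Consequently
\begin{equation}\label{temp}
\int e^{\kappa\cdot x}v^2(t)\,dx\quad\text{is tempered whenever }|\kappa|_*<\sqrt3.
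\end{equation}

\subsection{Continuation along the level sets}
Define
\[
\sigma(k)=k\cdot k+1,\quad\omega(k)=\xi\,\sigma(k),\quad\Sigma=\{\sigma=0\},\quad\T_s=\{k\in\C^3:|\Im k|_*<s\}.
\]
One checks that $d\omega\ne0$ at each point outside $\Sigma$ where $\omega$ is real.

\begin{lem}\label{connect}
Let $s>0$ and $\tau\in\R$. Every connected component of $(\{\omega=\tau\}\cap\T_s)\setminus\Sigma$ contains a real point. The set $\Sigma\cap\T_s$ is connected or empty.
\end{lem}

The proof is in the Appendix. We record one consequence. The negative Laurent coefficients of a function holomorphic on $\T_s\setminus\Sigma$ are locally holomorphic on the smooth hypersurface $\Sigma$. Therefore
\begin{equation}\label{remove}
\text{if such a function extends across one point of $\Sigma\cap\T_s$, it extends to $\T_s$.}
\end{equation}

\begin{prop}\label{hartogs}
Let $z\in C(\R;L^2)$ solve $\partial_tz+\partial_1(\Delta z-z+G)=0$. Suppose that $\|e^{\kappa\cdot x}z(t)\|_{L^1}$ is locally bounded and tempered for small $\kappa$, and that $\|e^{\kappa\cdot x}G(t)\|_{L^1}$ is tempered for $|\kappa|_*<s$. Then $\ha z(t,\cdot)$ extends holomorphically to $\T_s\setminus\Sigma$, and
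\begin{equation}\label{duhamel}
\ha z(t,k)=-i\xi\int_{\mp\infty}^te^{i(t-t')\omega(k)}\ha G(t',k)\,dt'\qquad\text{if }\pm\Im\omega(k)>0.
\end{equation}
\end{prop}
\begin{proof}
We may take $t=0$. The right-hand side of \eqref{duhamel} defines a holomorphic function $g$ on the dense open subset of $\T_s$ where $\Im\omega\ne0$. Since $\partial_t\ha z=i\omega\ha z-i\xi\ha G$, it equals $\ha z(0,\cdot)$ when $\Im k$ is small. Call a point \emph{regular} if $g$ extends holomorphically to a neighborhood of it. All real points are regular. By Lemma \ref{connect}, it suffices to show that the regular points form a closed subset of $(\{\omega=\tau\}\cap\T_s)\setminus\Sigma$, for each real $\tau$.

Let $k^*$ in this set be a limit of regular points of the set. Choose holomorphic coordinates $(w,\zeta)\in\C\times\C^2$ with $w=\omega-\tau$, centered at a regular point close to $k^*$. We can arrange that the chart contains the closed unit polydisc in $\zeta$ for small $w$, and that $k^*$ lies in the open polydisc. Expand $g=\sum_\alpha g_\alpha(w)\zeta^\alpha$.

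Since the center is regular, there are $r,\delta\in(0,1)$ such that $g_\alpha$ is holomorphic on $|w|\le r$ and $|g_\alpha|\le C\delta^{-|\alpha|}$ there. On each compact subset of $\{|w|=r\}\setminus\R$, the $g_\alpha$ are bounded uniformly in $\alpha$, because $g$ is holomorphic there on the whole polydisc. The remaining arcs can be taken arbitrarily short. Subharmonicity of $\log|g_\alpha|$ gives
\[
|g_\alpha(w)|\le C_\e\,\delta^{-\e|\alpha|}\qquad(|w|\le r/2)
\]
for every $\e>0$. The series therefore converges on the open unit polydisc, and $k^*$ is regular.
\end{proof}

\subsection{The singularity on the sphere}
By \eqref{temp} and Proposition \ref{hartogs}, $g=\ha v(0,\cdot)$ is holomorphic on $\T_{\sqrt3}\setminus\Sigma$. We now use the sign of the nonlinearity.

\begin{prop}\label{pole}
The function $\sigma g$ is holomorphic on $\T_{\sqrt3}$, and
\begin{equation}\label{poly}
\|e^{|x|/200}v(t)\|_{L^4}\le C\LR t^{1/40}.
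\end{equation}
\end{prop}
\begin{proof}
At $k=i\kappa$ we have $\omega=i\gamma$ with $\gamma=\kappa_1(1-|\kappa|^2)$. If $\gamma\neq0$, formula \eqref{duhamel} gives
\begin{equation}\label{positive}
|g(i\kappa)|=|\kappa_1|\int_{\gamma t<0}e^{-|\gamma t|}\int e^{\kappa\cdot x}v^2\,dx\,dt.
\end{equation}

First take $\kappa=(\pm1/T,\kappa')$ with $|\kappa'|=3/2$ and $T$ large. The points $i\kappa$ stay in a compact subset of $\T_{\sqrt3}\setminus\Sigma$, so \eqref{positive} is bounded. We obtain
\begin{equation}\label{trans}
\int_{-T}^T\int e^{\kappa'\cdot x'}v^2\,dx\,dt\le CT.
\end{equation}
Indeed, \eqref{positive} controls the region $|x_1|\le T$, and the rest is $O(1)$ by \eqref{temp} with $\kappa_1=\pm1/4$. By convexity, \eqref{trans} holds uniformly for $|\kappa'|\le3/2$.

Near the point $(1/2,i\sqrt5/2,0)\in\Sigma$, use the coordinates $(\sigma,\xi,\eta_2)$ and write $g=\sum_{n\in\mathbb Z}a_n(\xi,\eta_2)\sigma^n$. For real $\xi$ we have $\Im\omega=\xi\Im\sigma$. Then \eqref{duhamel} and \eqref{trans} give $|g|\le C/|\Im\sigma|$. On the circle $|\sigma|=r$ we have $\sigma-r^2/\sigma=2i\Im\sigma$. Integrating $g\,(\sigma-r^2/\sigma)\sigma^n$ over this circle yields
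\[
a_{-n-2}-r^2a_{-n}=O(r^{n+1}),\qquad n\ge0.
\]
Letting $r\to0$, we find that $a_{-n-2}=0$ for real $\xi$, and hence identically. By \eqref{remove}, $\sigma g$ is holomorphic on $\T_{\sqrt3}$.

Now let $\kappa=(\pm1,\pm1,\pm1)/\sqrt3$. Then $|g(i(1\pm1/T)\kappa)|\le CT$. The two signs correspond to the two half-lines in \eqref{positive}, and $|\gamma|\le3/T$. Summing over the eight vectors gives
\[
\int_{-T}^T\int e^{|x|/4}v^2\,dx\,dt\le CT.
\]
The function $v$ is bounded in $H^1$ and Lipschitz in $H^{-2}$, hence $\frac13$-H\"older in $L^2$. So if $a=\|v(t)\|_{L^2(|x|>R)}$, then $a^5\le C\LR te^{-R/4}$. Interpolating with $L^6$, and using that $a$ is bounded, we get
\[
\|v(t)\|_{L^4(|x|>R)}\le Ca^{1/8}\le C\LR t^{1/40}e^{-R/160}.
\]
This implies \eqref{poly}.
\end{proof}

\subsection{Proof of Theorem \ref{rigid}}
Fix $h\in\R$ and put
\[
z(t)=v(t+h)-v(t),\qquad G(t)=\bigl(v(t+h)+v(t)\bigr)z(t).
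\]
Then $z$ solves the equation of Proposition \ref{hartogs}. The function
\[
\ha z(0)=(e^{ih\omega}-1)g-i\xi\int_0^he^{i(h-t)\omega}\ha{v^2}(t)\,dt
\]
is holomorphic on $\T_{\sqrt3}$, by Proposition \ref{pole}. In view of \eqref{remove} and Duhamel's formula on $[0,t]$, whenever Proposition \ref{hartogs} applies to $z$ on a tube, $\ha z(t,\cdot)$ is holomorphic on that entire tube.

Let $\delta=1/600$ and $W_\theta(t)=\exp(-\theta|t|^{1/5})$ for $0<\theta\le1$. We claim that, for all integers $m\ge0$,
\begin{equation}\label{step}
\sup_{|\kappa|_*\le(m+1)\delta}\|W_\theta e^{\kappa\cdot x}z\|_{L^2_tL^4_x}
\le\frac C{(m+1)^{1/4}}\sup_{|\kappa|_*\le(m+3)\delta}\|W_\theta e^{\kappa\cdot x}G\|_{L^2_{t,x}},
\end{equation}
with $C$ independent of $m$ and $\theta$.

Assume that the right-hand side is finite. Then $\ha z(t,\cdot)$ is holomorphic on $\T_{(m+3)\delta}$. Let $N(k)$ and $B(k)$ be the $L^2_t$ norms of $W_\theta\ha z(\cdot,k)$ and $W_\theta\ha G(\cdot,k)$. With $\gamma=|\Im\omega(k)|$, formula \eqref{duhamel} and Young's inequality give
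\begin{equation}\label{NB}
N\le|\xi|B\int_0^\infty e^{-\gamma t+t^{1/5}}dt\le\frac{2|\xi|}\gamma\exp\bigl((2/\gamma)^{1/4}\bigr)B.
\end{equation}
Let $|\Im k|_*\le(m+2)\delta$, and let $\mathcal B$ be the complex ball of radius $\delta/2$ around $k$. By equivalence of norms on cubic polynomials,
\[
\Lambda:=\sup_{\mathcal B}|\Im\omega|\gtrsim|\nabla\omega(k)|+|\nabla^2\omega(k)|+1\gtrsim(1+|\xi|)(1+|k|).
\]
For the last inequality, use $\nabla\omega=(3\xi^2+\eta\cdot\eta+1,\,2\xi\eta)$ and distinguish the cases $|\eta|\ge|\xi|$ and $|\eta|<|\xi|$.

The sublevel estimate for real cubic polynomials \cite{BG} says that $\gamma\le\e\Lambda$ on a subset of $\mathcal B$ of relative measure at most $C\e^{1/3}$. Hence $\log(\Lambda/\gamma)$ and $\gamma^{-1/4}$ have bounded means on $\mathcal B$. If $t$ is restricted to a bounded interval, $\log N$ is plurisubharmonic. Average the logarithm of \eqref{NB} over $\mathcal B$, use Jensen's inequality, and let the interval grow. We obtain
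\[
(1+|k|)^2N(k)^2\le C\int_{\mathcal B}B^2.
\]
Now integrate in $\Re k$ and apply the Paley--Wiener theorem. For $f=W_\theta e^{\kappa\cdot x}z$ and $|\kappa|_*\le(m+1)\delta$, this bounds $(1+|\kappa|)\|f\|_{L^2}+\|\nabla f\|_{L^2}$ by a constant times the supremum on the right of \eqref{step}. Since $\|f\|_{L^4_x}\lesssim\|f\|_{L^2_x}^{1/4}\|\nabla f\|_{L^2_x}^{3/4}$, we get \eqref{step} for $|\kappa|_*=(m+1)\delta$. Convexity in $\kappa$ gives the remaining cases.

Fix a large integer $n$, and for $0\le m\le n$ put
\[
A_m=\sup_{|\kappa|_*\le m\delta}\bigl\|W_{\frac12+\frac m{2n}}\,e^{\kappa\cdot x}z\bigr\|_{L^2_tL^4_x}.
\]
The number $A_0$ is finite and does not depend on $n$. We have $\LR t^{1/40}\le Cn^{1/8}\exp(|t|^{1/5}/2n)$. So \eqref{poly} and \eqref{step} give $A_{m+1}\le Cn^{1/8}(m+1)^{-1/4}A_m$. Therefore
\[
\|W_1z\|_{L^2_tL^4_x}\le A_n\le C^nn^{n/8}(n!)^{-1/4}A_0\longrightarrow0\qquad(n\to\infty).
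\]
Thus $z=0$ for every $h$, and $\Delta v-v+v^2=0$. In particular $v=(1-\Delta)^{-1}v^2>0$. Positive $H^1$ solutions of this equation are translates of $Q$ by \cite{GNN,Kwong}. \qed

\section{Averaged fluxes}
From now on $u$ is an arbitrary solution of \eqref{ZK}. Let $\mathcal X$ be the weak closure in $H^1$ of $\{u(t,x+\cdot):t\in\R,\ x\in\R^3\}$. It is a compact metrizable space, on which the flow and the translations act continuously. We identify each element with the solution it generates.

For $f\ne0$, define the center $X(f)\in\R^3$ by $\int f^2\tanh(x_i-X_i)\,dx=0$, $i=1,2,3$. Let $\mathcal Y$ be the Borel set of nonzero elements of $\mathcal X$ with center $0$. For $U\in\mathcal Y$ write $X(t)=X(U(t))$. Then
\[
U\longmapsto U^s=U(s+\cdot,X(s)+\cdot)
\]
is a Borel flow on $\mathcal Y$ that preserves $M$ and $E$.

\subsection{Invariant measures}
\begin{prop}\label{ergodic}
Let $\PP$ be an ergodic invariant probability measure on $\mathcal Y$, and let $M$, $E$ be the almost sure values of the mass and energy. Then almost every $U$ is coherent with velocity $V=M^{-1}\EE\int j$. If $\EE\|U(0)\|_{H^2}^2<\infty$, then $\EE\int q=V_1E$.
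\end{prop}
\begin{proof}
By the ergodic theorem, the forward and backward time averages of $\int j$ and of
\[
\int_{|x-X(t)|>R}U^2+|\nabla U|^2+|U|^3,\qquad R\in\mathbb N,
\]
converge almost surely to their means. The latter means tend to zero as $R\to\infty$. Fix such a $U$ and a sequence $T\to\pm\infty$.

For $0\le s\le1$, let $\nu_T(s)$ be the image of $U^2(sT)\,dx$ under $x\mapsto x/T$. By \eqref{mass}, these measures are tight and equicontinuous in $s$. A subsequence converges to a continuous family of measures of mass $M$. By the tail bound, the limit is a point mass for almost every $s$, and hence for every $s$. Write it as $M\delta_{\gamma(s)}$. Then $X(sT)/T\to\gamma(s)$ in measure. Apply \eqref{mass} with $\chi=\psi(x/T)$, where $\psi\in C_c^\infty$ equals $x_i$ near $\gamma([0,1])$. This gives $M\gamma(s)=s\,\EE\int j$, which proves coherence.

Under the $H^2$ assumption, we can add $|q|$ to the tail integrals, and \eqref{energy} holds with equality. Apply it with $\chi=\psi(x_1/T)$, where $\psi\in C_c^\infty(\R)$ equals $x_1$ on a large interval. For almost every $s$, along a subsequence, we obtain $E\,sV_1=s\,\EE\int q$.
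\end{proof}

\subsection{Solutions with nonzero velocity}
\begin{lem}\label{virial}
Let $U$ be coherent with velocity $V$. Suppose that, for some $R=R(T)=o(T^{1/3})$,
\[
\frac1T\int_0^T\int_{|x'|>R}|U|^3\,dx\,dt\to0\qquad(T\to\infty).
\]
Then $V_1M(U)+6E(U)\ge0$.
\end{lem}
\begin{proof}
We may assume $R\to\infty$. Let $\ell=T^{2/3}$. Let $P$ be a smooth Fourier cutoff to $|\xi|\lesssim1/\ell$, with symbol in $[0,1]$ and equal to $1$ for $|\xi|\le1/\ell$. Put $h=U-PU$. Then
\[
\partial_th+\partial_1(\Delta h+h^2+r)=0,\qquad r=U^2-h^2-P(U^2).
\]
Bernstein's inequality in $x_1$ gives $\|r\|_{L^2}\lesssim\ell^{-1/2}\|U\|_{L^4_{x'}L^2_{x_1}}^2\lesssim\ell^{-1/2}$, and also $\|PU\|_{L^3}\to0$ uniformly in time.

Let $\phi$ be a smooth function on $\R^2$ whose derivatives of positive order are bounded, with $\nabla^2\phi\le I$ and $\phi=|x'|^2/2$ on the unit disc. Put $Z=R(\nabla\phi)(x'/R)$. Then
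\begin{align*}
\frac d{dt}\int h\,Z\cdot\nabla'\partial_1^{-1}h
&=\int(\Delta h+h^2+r)(2Z\cdot\nabla'h+h\operatorname{div}Z)\\
&\ge-2\int|\nabla'U|^2+\frac13\int h^3\operatorname{div}Z-C(R^{-2}+R\ell^{-1/2}).
\end{align*}
The differentiated quantity is $O(R\ell)=o(T)$. Thus the average over $[0,T]$ of
\[
\int2|\nabla'U|^2-\tfrac23U^3=\int j_1+6E(U)
\]
is at least $-o(1)$.

Finally, apply \eqref{mass} with $\chi=\psi(x_1/T)$, where $\psi'\in C_c^\infty$, $0\le\psi'\le1$, and $\psi(x_1)=x_1$ for $|x_1|\le|V|+1$. The gradient terms of $j_1$ are negative, and by coherence the cubic term is concentrated where $\psi'=1$. Hence $V_1M(U)\ge\limsup\frac1T\int_0^T\int j_1$.
\end{proof}

\begin{prop}\label{moving}
If $V\ne0$ in Proposition \ref{ergodic}, then $V_1M+6E\ge0$.
\end{prop}
\begin{proof}
We attach to $U$ a nonzero transverse profile that does not change in time. Put $v=|V|$. By coherence, $X(t)=Vt+o(t)$.

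Let $K$ solve $\partial_tK+\partial_1\Delta K=0$, where $K(0)\ge0$, $K(0,0)>0$ and $\ha K(0)\in C_c^\infty(\{|k|<1\})$. Then
\begin{equation}\label{kernel}
|K(t,x)|\lesssim\LR t^{-1},\qquad|K(t,x)|\lesssim_N\LR x^{-N}\quad\text{for }|x|\ge4|t|,
\end{equation}
and the same holds for the derivatives of $K$. The second bound follows from nonstationary phase. For the first, note that the fundamental solution is $|t|^{-1}\mathcal A(t^{-1/3}x)$, where $\mathcal A$ is a multiple of
\[
\int_0^\infty\sin\Bigl(\xi^3+x_1\xi-\frac{|x'|^2}{4\xi}\Bigr)\frac{d\xi}\xi.
\]
If $N$ is the size of the largest of the three monomials on a dyadic block, that block contributes $O(\min(N,N^{-1/3}))$ by van der Corput's lemma. So $\mathcal A$ is bounded.

For large $r$, put $K_r(t,x)=r^{-1}K(t/r^3,x/r)$ and
\[
G_U(x)=\iint K_r(t,z-x)\,U^2(t,z)\,dz\,dt.
\]

\emph{Step 1: convergence and invariance.} For large $|t|$, the ball $|z|\le v|t|/2$ lies in the annulus $v|t|/4\le|z-X(t)|\le2v|t|$. The expected mass in this annulus is integrable with respect to $dt/|t|$, by invariance and Fubini's theorem. Together with \eqref{kernel}, this gives almost surely
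\begin{equation}\label{conv}
\int_{|t|\ge1}\ \sup_{|x|\le v|t|/4}\int|K_r(t,z-x)|\,U^2(t,z)\,dz\,dt<\infty.
\end{equation}
So $G_U$ is well defined and smooth. Next,
\[
\frac d{dt}\int U\,K_r(t,\cdot-x)=\int U^2\,\partial_1K_r(t,\cdot-x),
\]
and the differentiated integral tends to zero as $t\to\pm\infty$, by coherence and \eqref{kernel}. Hence $G_U$ depends only on $x'$. The same argument applies to the time translates of $\Delta K_r$. Since $\partial_tK_r=-\partial_1\Delta K_r$, translating $K_r$ in time does not change $G_U$. Therefore
\begin{equation}\label{cov}
G_{U^s}(x')=G_U(x'+X'(s)).
\end{equation}

\emph{Step 2: decay.} Average $G_U$ in $x_1$ against $T^{-1}\varphi'(x_1/T)$. For fixed $x'$, the times $|t|\ge8T/v$ contribute $o(1)$ as $T\to\infty$, by \eqref{conv}. For $|t|\le8T/v$, the symbol of the averaged kernel decays rapidly in $T\xi$, and each $\eta$-derivative costs at most a factor $C(1+T|\xi|)$. So this kernel is $O(T^{-1}\LR{z'-x'}^{-3})$. Fatou's lemma gives $G_U\in L^1(\R^2)$. The same holds for all derivatives, so $G_U(x')\to0$ as $|x'|\to\infty$.

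\emph{Step 3: nonvanishing.} Fix $R$ so large that
\[
\mathcal G=\{U:|X(s)-Vs|\le R+v|s|/4\text{ for all }s\}
\]
has positive measure. Call $s$ good if $U^s\in\mathcal G$. Set
\[
I(z)=\int_{s\text{ good}}K_r(-s,z-X(s))\,ds.
\]
We claim that the integral of the absolute value is bounded uniformly in $U$, $z$ and large $r$. Good times satisfy $|X(s)-X(s')|\ge\frac34v|s-s'|-R$. This controls the region where the second bound in \eqref{kernel} applies. The remaining good times satisfy $|z-X(s)|\le4|s|/r^2$. If $s_0$ is one of them, they all lie within $C(R+|s_0|/r^2)$ of $s_0$, and there $|K_r|\lesssim r^2/(r^3+|s_0|)$. This proves the claim.

By invariance and Fubini's theorem,
\[
\EE\bigl[1_{\mathcal G}\,G_U(0)\bigr]=\EE\int U^2(0,z)\,I(z)\,dz.
\]
For fixed $z$, substitute $s=r\lambda$. The ergodic theorem and \eqref{kernel} give, almost surely,
\[
I(z)\to\PP(\mathcal G)\int K(0,-\lambda V)\,d\lambda>0\qquad(r\to\infty).
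\]
By dominated convergence we can fix $r$ such that $G_U\not\equiv0$ with positive probability. By \eqref{cov} and ergodicity, this then holds almost surely.

Let $d(U)<\infty$ be the largest modulus of a point where $|G_U|$ is maximal. By \eqref{cov}, $|X'(s)|\le d(U)+d(U^s)$. So, by the ergodic theorem, the set of times with $|X'(s)|>R$ has upper density tending to zero as $R\to\infty$. Together with the tail bound in the proof of Proposition \ref{ergodic}, this verifies the hypothesis of Lemma \ref{virial}.
\end{proof}

\subsection{The flux inequality}
\begin{prop}\label{flux}
Assume that \textnormal{(B)} fails. Let $t_n,L_n\to\infty$, $\beta_n\to\beta>0$, $y_n\in\R$ and $0\le T_n=O(L_n)$. Put
\[
\Delta_n=\F_{\beta_n}(t_n+T_n,y_n+\beta_nT_n,L_n)-\F_{\beta_n}(t_n,y_n,L_n),
\]
and $\rho_n=\varphi'\bigl((x_1-y_n-\beta_n(t-t_n))/L_n\bigr)$.

\textnormal{(i)} We have $\limsup\Delta_n\le0$.

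\textnormal{(ii)} Suppose that $T_n\sim L_n$ and $\Delta_n\to0$. If $|\psi_n|\le C\rho_n$ and $\|\nabla_{t,x}\psi_n\|_\infty\to0$, then the averages over $[t_n,t_n+T_n]$ of
\[
\int\psi_n(6e+\beta u^2)\,dx\qquad\text{and}\qquad\int\psi_n(j-\beta u^2e_1)\,dx
\]
tend to zero.
\end{prop}
\begin{proof}
We pass to subsequences freely. By the first bound in Lemma \ref{kato}, we may assume $T_n/L_n\to A>0$. For a density $g$, write
\[
[g]_n=\frac1{T_n}\int_{t_n}^{t_n+T_n}\!\!\int\rho_n\,g(u)\,dx\,dt.
\]
By \eqref{mass} and \eqref{energy}, $\Delta_n\le-(T_n/L_n)[\mathcal D]_n+o(1)$, where
\begin{equation}\label{diss}
\begin{split}
\mathcal D&=\beta(6e+\beta u^2)-6q-\beta j_1\\
&=-6q+4\beta|\nabla u|^2+2\beta(\partial_1u)^2+\beta^2u^2-\tfrac{10}3\beta u^3.
\end{split}
\end{equation}

\emph{Step 1: a limit measure.} On the locally compact space $\mathcal X\setminus\{0\}$ consider
\[
m_n=\frac1{T_n}\int_{t_n}^{t_n+T_n}\!\!\int\rho_n(t,x)\,\delta_{u(t,x+\cdot)}\,dx\,dt.
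\]
On a compact subset, the mass in some fixed ball is bounded from below. So $u(t,x+\cdot)$ lies in that subset only for $x$ in a set of bounded measure. Hence $m_n$ converges vaguely to a Radon measure $m$. It is carried by limits of $u$. It is invariant under the flow and under translations, because $T_n\to\infty$ and $\nabla_{t,x}\rho_n\to0$.

We identify $\mathcal X\setminus\{0\}$ with $\mathcal Y\times\R^3$. Translation invariance gives $m=\mu\otimes dx$, and $\mu$ is invariant under $U\mapsto U^s$.

\emph{Step 2: lower semicontinuity.} Let $g$ be one of $u^2$, $\pm u^3$, $-q$, or $(\partial_\nu u)^2$ with $|\nu|=1$. We claim that
\begin{equation}\label{fatou}
\liminf\,[g]_n\ge\int_{\mathcal Y}\int_{\R^3}g(U(0))\,dx\,d\mu(U).
\end{equation}
Let $D=[0,1]^3$ and write $\int\rho_ng=\int\bigl(\int_{x+D}\rho_ng\bigr)dx$. By \eqref{cube}, the points $x$ with $\|u\|_{L^2(x+D)}\le\delta$ contribute at least $-C\delta-o(1)$. The other points form a set of bounded measure. They correspond to a relatively compact open subset of $\mathcal X\setminus\{0\}$.

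Suppose now that $f_n\rightharpoonup f$ in $\mathcal X$ and that translates $\tilde\rho_n$ of $\rho_n$ converge on $D$ to a constant $a$. Then
\[
\liminf\int_D\tilde\rho_n\,g(f_n)\ge a\int_Dg(f),
\]
where $0\cdot\infty=0$. Only $g=-q$ needs comment. If $a=0$, use \eqref{cube}. If $a>0$, a subsequence with bounded left-hand side has $\partial_1f_n$ bounded in $H^1(D)$, so the cubic term converges.

Fatou's lemma for the measures $m_n$, followed by $\delta\to0$, now gives \eqref{fatou}. Since $\Delta_n$ is bounded, \eqref{fatou} and \eqref{cube} also show that $\int\|U(0)\|_{H^2}^2\,d\mu<\infty$.

\emph{Step 3: the sign.} Decompose the finite invariant measure $M\,d\mu$ into ergodic components. By Proposition \ref{ergodic} and \eqref{fatou},
\begin{equation}\label{lower}
\liminf\,[\mathcal D]_n\ge\int(\beta-V_1)(6E+\beta M)\,d\mu.
\end{equation}
If $V\notin\Gamma$, the component is a soliton $Q_c$ by Theorem \ref{rigid}. The integrand then equals $(\beta-c)^2M$, by \eqref{EQ}. If $V\in\Gamma$, then $V_1\le0$ and $E\ge0$. This follows from Proposition \ref{moving} when $V\neq0$, and from the failure of (B) when $V=0$. The integrand is then at least $\beta^2M$. This proves (i).

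If $\Delta_n\to0$, both sides of \eqref{lower} vanish. Thus $\mu$ is carried by $Q_\beta$. By \eqref{diss}, equality holds in \eqref{fatou} for $u^2$, $u^3$ and every $(\partial_\nu u)^2$. Repeat Steps 1 and 2 for these densities with the weights $C\rho_n\pm\psi_n$. The two limit measures add up to $2C\mu$, so both are carried by $Q_\beta$. The two inequalities \eqref{fatou} add up to an equality, so both are equalities. By polarization this also covers the products $\partial_1u\,\partial_iu$. Since $6e+\beta u^2$ and $j-\beta u^2e_1$ have integral zero for $Q_\beta$, (ii) follows.
\end{proof}

\section{Proof of Theorem \ref{main}}
Assume that (B) fails and that $M_0=M(u_0)>0$. Let $\mathcal K\subset\R^2$ be the compact set of all limits of $(6\mathcal E,\mathcal M)$ along sequences of cuts with $t_n,L_n\to\infty$. Define
\[
\Phi(\beta)=\min_{(a,m)\in\mathcal K}(a+\beta m),\qquad\beta>0.
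\]
This function is concave. Let $\mathcal S$ be the countable set where it is not differentiable. If $\beta\notin\mathcal S$, the minimizer is unique and has $m=\Phi'(\beta)$.

We have $(0,0)\in\mathcal K$. The Gagliardo--Nirenberg inequality on unit cubes shows that $a\ge-Cm$ on $\mathcal K$. Hence $\Phi(\beta)=0$ for large $\beta$.

\subsection{Speeds outside $\mathcal S$}
\begin{lem}\label{empty}
Let $\beta\notin\mathcal S$ and $\delta>0$. There is $\e_0>0$ such that, if $t,L\ge1/\e_0$ and $\F_\beta(t,y,L)\le\Phi(\beta)+\e_0$, then $\|u(t)\|_{L^2(|x_1-y|\le L/4)}\le\delta$.
\end{lem}
\begin{proof}
Take cuts $(t_n,y_n,L_n)$ with $t_n,L_n\to\infty$ and $\F_\beta\to\Phi(\beta)$. Move them with speed $\beta$ for a time $L_n$. By Proposition \ref{flux}(i) and the definition of $\Phi$, we have $\F_\beta\to\Phi(\beta)$ uniformly on this interval. So Proposition \ref{flux}(ii) applies.

Consider the two narrower moving cuts with profiles $\varphi(4r\pm1)$ in place of $\varphi(r)$. Since $|\varphi(4r\pm1)-\varphi(r)|\le C\varphi'(r)$, the time average of $\F_\beta$ tends to $\Phi(\beta)$ for both of them. Both are therefore almost minimizing at most times. By uniqueness of the minimizer, their masses converge in measure to $\Phi'(\beta)$.

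The difference of the two masses is Lipschitz in time with constant $C/L_n$, by \eqref{mass}. So it tends to zero at $t=t_n$. Finally, $\varphi(4r+1)-\varphi(4r-1)\ge1/2$ for $|r|\le1/4$.
\end{proof}

\begin{prop}\label{gap}
Let $\beta\notin\mathcal S$. There is $\eta>0$ such that $\|u(t)\|_{H^1(|x_1-\beta t|\le\eta t/3)}\to0$. Moreover,
\begin{equation}\label{limits}
\int_{x_1>\beta t}(6e+\beta u^2)\to\Phi(\beta),\qquad\int_{x_1>\beta t}u^2\to\Phi'(\beta).
\end{equation}
\end{prop}
\begin{proof}
Take $\delta=\delta(\beta)$ from Lemma \ref{kato}, then $\e_0$ from Lemma \ref{empty}, and let $0<\eta\le\min(\beta/2,\e_0/8M_0)$. Let $(t_0,y_0,L_0)$ run through a minimizing sequence of cuts. The symbol $o(1)$ refers to this sequence. Put
\[
y(t)=y_0+\beta(t-t_0),\qquad L(t)=\max\bigl(L_0,\tfrac\eta4|t-t_0|\bigr),\qquad f(t)=\F_\beta(t,y(t),L(t)).
\]
Let $t_1=t_0+4L_0/\eta$. By Proposition \ref{flux}(i), $f\le\Phi(\beta)+o(1)$ on $[t_0,t_1]$.

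Suppose that $f\le\Phi(\beta)+\e_0/2$ on $[t_0,T]$. Let $t\in[t_1,T]$ and $s=(t_0+t)/2$. Then $t-s\le4L(s)/\eta$. For $|\beta'-\beta|\le\eta$, Proposition \ref{flux}(i) with speed $\beta'$ gives
\[
\F_\beta\bigl(t,y(s)+\beta'(t-s),L(s)\bigr)\le f(s)+2\eta M_0+o(1)\le\Phi(\beta)+\e_0.
\]
The error is uniform in $t$, $T$ and $\beta'$. The centers of these cuts fill the interval of radius $\eta(t-t_0)/2=2L(t)$ around $y(t)$. By Lemma \ref{empty},
\begin{equation}\label{small}
\|u(t)\|_{L^2(D)}\le\delta\quad\text{for all unit cubes $D$ meeting }|x_1-y(t)|\le2L(t).
\end{equation}
Lemma \ref{kato} now gives
\[
f(T)\le f(t_1)+C\int_{t_1}^\infty L^{-3}dt\le\Phi(\beta)+o(1).
\]
By continuity, this bound and \eqref{small} hold for all later times.

It follows from Lemma \ref{kato} that $\mathcal M$ and $\mathcal E$ converge along every family of cuts $(t,bt,b't)$ whose layers lie in $|x_1-\beta t|\le0.45\,\eta t$. It also follows that
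\[
\int^\infty\|u(t)\|_{H^1(|x_1-\beta t|\le0.4\,\eta t)}^2\,\frac{dt}t<\infty.
\]
Choose two such families whose weights differ by $1$ on $|x_1-\beta t|\le\eta t/3$ and agree outside $|x_1-\beta t|\le0.4\,\eta t$. The differences of their masses and energies converge, and the last bound shows that the limits are zero. Hence the $L^2$ norm, the cubic term and then the gradient tend to zero in this region.

The layer of $(t,y(t),L(t))$ eventually lies in that region. So the two integrals in \eqref{limits} converge, and the first limit is at most $\Phi(\beta)+o(1)$. The limit point in $\mathcal K$ is therefore the minimizer.
\end{proof}

By Proposition \ref{gap}, $\Phi$ is affine near each point outside $\mathcal S$. So $\mathcal S$ is closed in $(0,\infty)$. Also, $u(t)\to0$ in $H^1(x_1/t\in J)$ for every closed interval $J\subset(0,\infty)\setminus\mathcal S$. This includes unbounded $J$, by \eqref{limits} and because $\Phi$ vanishes for large $\beta$.

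\subsection{Isolated points of $\mathcal S$}
Let $c$ be an isolated point of $\mathcal S$. Call a sequence of cuts \emph{$c$-local} if $t_n,L_n\to\infty$, $L_n=o(t_n)$ and $y_n=ct_n+o(t_n)$.

\begin{lem}\label{level}
Along every $c$-local sequence of cuts, $\F_c\to\Phi(c)$.
\end{lem}
\begin{proof}
Let $\mathcal K_c\subset\mathcal K$ be the compact set of limits along $c$-local sequences, and put $\Psi(\beta)=\max_{\mathcal K_c}(a+\beta m)$. This function is convex. Suppose that $\Psi(c)>\Phi(c)$. Choose a point of differentiability $\beta\ne c$ of $\Psi$, so close to $c$ that
\begin{equation}\label{choice}
\Psi(\beta)>\Phi(c)+|\beta-c|M_0.
\end{equation}

We run the preceding arguments backward in time. In that direction $\F_\beta$ is almost nondecreasing, and it is bounded above by $\Psi(\beta)+o(1)$ on $c$-local sequences. This class is preserved by the moves in the proof of Lemma \ref{empty}. That proof therefore gives the same conclusion for cuts satisfying
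\[
t,L\ge1/\e_0,\qquad L+|y-ct|\le\e_0t,\qquad\F_\beta\ge\Psi(\beta)-\e_0.
\]
Let $(t_0,y_0,L_0)$ run through a $c$-local maximizing sequence. Define $y(t)$, $L(t)$ and $f(t)$ for $t\le t_0$ by the formulas in the proof of Proposition \ref{gap}, now also requiring $\eta\le|\beta-c|$. If $\e_1>0$ is small, all the cuts used in that proof satisfy $L+|y-ct|\le\e_0t$ for $(1-\e_1)t_0\le t\le t_0$. The continuity argument, with the inequalities reversed, gives
\[
f((1-\e_1)t_0)\ge\Psi(\beta)-o(1).
\]

At the time $t=(1-\e_1)t_0$ we have $|y(t)-ct|=|\beta-c|\e_1t_0+o(t_0)$ and $L(t)=\eta\e_1t_0/4$. So $x_1/t$ stays, on the layer, in a fixed compact subinterval of one of the two components of $(0,\infty)\setminus\mathcal S$ adjacent to $c$. There $\F_c\to\Phi(c)$, by \eqref{limits} and the continuity of $\Phi$. This contradicts \eqref{choice}.
\end{proof}

\begin{lem}\label{profile}
Let $t_n\to\infty$ and $x_{n,1}/t_n\to c$. If $u(t_n,x_n+\cdot)\rightharpoonup U(0)\ne0$, then $U(0)$ is a translate of $Q_c$.
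\end{lem}
\begin{proof}
By Theorem \ref{rigid}, it suffices to show that $U$ is coherent with velocity $ce_1$. Let $T_m\to\pm\infty$, $\e>0$ and $L_m=\e|T_m|$. Let $0\le\psi\le1$ be smooth, supported in $|x|\le1/2$ and equal to $1$ near $0$.

By weak continuity of the flow, we can choose $n=n(m)$ so large that $T_m=o(t_n)$ and that
\[
\int u^2(t_n+s,x_n+x)\,\psi\Bigl(\frac{x-cse_1}{L_m}\Bigr)dx
\]
differs by $o(1)$ from the corresponding integral for $U(s)$, for $s=0$ and $s=T_m$. By Lemma \ref{level}, Proposition \ref{flux}(ii) applies between these two times with $\beta=c$. Use it with the weights given by the components of $\nabla\psi$. Then \eqref{mass} shows that the two values of the integral differ by $o(1)$. Hence
\[
\int U^2(T_m)\,\psi\Bigl(\frac{x-cT_me_1}{L_m}\Bigr)dx\to M(U).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $c$ be isolated in $\mathcal S$. Choose $\zeta\in C_c^\infty(0,\infty)$ equal to $1$ near $c$, whose support contains no other point of $\mathcal S$. Put $u^c=\zeta(x_1/t)u$. By \eqref{limits},
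\[
M(u^c)\to m_c:=\Phi'(c-)-\Phi'(c+)>0,\qquad6E(u^c)+cM(u^c)\to0.
\]
Let $t_n\to\infty$. By Proposition \ref{gap} and Lemma \ref{profile}, every nonzero weak limit of translates of $u^c(t_n)$ is a translate of $Q_c$. A bounded sequence in $H^1$ with no nonzero weak limit of translates tends to zero in $L^3$ \cite{Lions}. Each extracted profile removes the mass $M(Q_c)$. So, after finitely many extractions and along a subsequence,
\[
u^c(t_n)=\sum_{i=1}^NQ_c(\cdot-p_i^n)+r_n,\qquad|p_i^n-p_k^n|\to\infty\ \ (i\neq k),\qquad\|r_n\|_{L^3}\to0,
\]
with $r_n(p_i^n+\cdot)\rightharpoonup0$ for each $i$. By \eqref{EQ},
\[
3\|\nabla r_n\|_{L^2}^2+c\|r_n\|_{L^2}^2=6E(u^c(t_n))+cM(u^c(t_n))+o(1)\to0.
\]
In particular $N=m_c/M(Q_c)\ge1$ does not depend on the sequence.

Hence $u^c(t)-\sum_{i\le N}Q_c(\cdot-p_i(t))\to0$ in $H^1$ as $t\to\infty$, for some mutually diverging points $p_i(t)$. By weak continuity of the flow, they can be labeled so that $p_i(t+s)-p_i(t)\to cse_1$ uniformly for $0\le s\le1$. Thus $p_i(t)/t\to ce_1$.

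The jumps of $\Phi'$ add up to at most $M_0$, and $m_c\ge\sqrt c\,M(Q)$. So $\mathcal S$ has only finitely many isolated points in each interval $[\beta,\infty)$. A countable closed subset of $(0,\infty)$ is the closure of its isolated points. Hence every point of $\mathcal S$ is isolated. Listing each $c\in\mathcal S$ with multiplicity $m_c/M(Q_c)$ gives (A).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $u(t_n,x_n+\cdot)\rightharpoonup U(0)\neq0$, the hypothesis forces $x_n'$ to be bounded. Then $\sup_t\|U(t)\|_{L^3(|x'|>R)}\to0$ as $R\to\infty$. Lemma \ref{virial} excludes (B).
\end{proof}

\section{Appendix (Proof of Lemma \ref{connect})}
A point of $\Sigma$ has the form $a+i\kappa$ with $a\perp\kappa$ and $|\kappa|^2=1+|a|^2$. Shrink $a$ to $0$, keeping the direction of $\kappa$, and then move $\kappa$ along a meridian to the circle $\kappa_1=0$. The norm $|\kappa|_*$ does not increase. So $\Sigma\cap\T_s$ is connected or empty.

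If $\tau=0$, the set in the lemma is a convex tube in $\{\xi=0\}$ with a proper analytic subset removed. It is connected and contains $0$.

Let $\tau\ne0$. Put $\eta_\pm=\eta_1\pm i\eta_2$. Then
\[
\eta\cdot\eta=\eta_+\eta_-,\qquad4|\Im\eta|^2=|\eta_+|^2+|\eta_-|^2-2\Re(\eta_+\eta_-).
\]
We can make $|\eta_+|$ and $|\eta_-|$ equal by a continuous deformation that fixes $\eta_+\eta_-$ and does not increase $|\Im\eta|$. After this, $\eta=\zeta\nu$ with $\zeta\in\C$ and $\nu$ a real unit vector.

Put $X=\xi+\zeta/\sqrt3$, $Y=\xi-\zeta/\sqrt3$ and $P(X)=X^3+X$. It remains to consider the smooth curve and the function
\[
P(X)+P(Y)=2\tau,\qquad H=3(\Im\xi)^2+(\Im\zeta)^2=\tfrac32\bigl((\Im X)^2+(\Im Y)^2\bigr).
\]
We must show that every component of $\{H<s^2\}$ on this curve contains a zero of $H$.

Suppose first that the component is unbounded. If $|X|$ is large and $H<s^2$, then $Y$ lies on the branch $Y=-X+O(X^{-2})$, since the other two roots have large imaginary parts. This branch is real for real $X$, and $\Re(dY/dX)<0$. Moving $X$ vertically to the real axis decreases both $|\Im X|$ and $|\Im Y|$ to zero.

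If the component is bounded, it contains a local minimum of $H$. We show that $H=0$ at every local minimum. Write $X=x_1+iy_1$ and $Y=x_2+iy_2$. At a critical point,
\[
y_1P'(Y)=y_2P'(X).
\]
Assume $H>0$. Since $P'>0$ on $\R$, both $y_1$ and $y_2$ are nonzero. The imaginary part of this relation gives $x_1=x_2=:x$. With $A=3x^2+1$, its real part and the imaginary part of the equation of the curve read
\[
(y_1-y_2)(A+3y_1y_2)=0,\qquad(y_1+y_2)(A-y_1^2+y_1y_2-y_2^2)=0.
\]
If $A=-3y_1y_2$, the second equation becomes $(y_1+y_2)^3=0$. So there are two cases.

\smallskip
\noindent\underline{Case $y_1=y_2=y$, $A=y^2$.}

Here $\zeta=0$, $\xi=x+iy$ and $3\xi^2+1=2iy(3x+iy)$. Use $\zeta$ as a local coordinate. Then $\xi$ changes by $-\xi\zeta^2/(3\xi^2+1)+O(|\zeta|^4)$, and $H$ changes by
\[
\frac12|\zeta|^2+\frac12\Re\Bigl(\frac{3x+5iy}{3x+iy}\,\zeta^2\Bigr)+O(|\zeta|^4).
\]
The fraction has modulus greater than $1$, so this is not a local minimum.

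\smallskip
\noindent\underline{Case $y_1=-y_2=y$, $A=3y^2$.}

Here $\xi=x$, $\zeta^2=-A$, $H=A$ and $\tau=-2x^3$, so $x\ne0$. Follow the path $\xi=x(a+ib)$, where $b=\sqrt{a-a^2}$ and $a<1$ is close to $1$. From $\zeta^2=\tau/\xi-\xi^2-1$ we get
\[
-\Re\zeta^2=1+x^2(2+a^2-b^2),\qquad\Im\zeta^2=2x^2b\,(a^{-1}-a)=O\bigl((1-a)^{3/2}\bigr).
\]
Since $2(\Im\zeta)^2=|\zeta^2|-\Re\zeta^2$, it follows that
\[
H=A-x^2(1-a)^2+O\bigl((1-a)^3\bigr).
\]
This is not a local minimum either. \qed

\end{document}
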